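\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\left\langle{#1}\right\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}

\title{Stable singularities of the geometric polyharmonic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed hypersurfaces of $\R^{n+1}$ moving with normal velocity $-(-\Delta)^pH$, $p\ge1$. This family contains surface diffusion and the geometric triharmonic heat flow. For every $p$ and every $n\ge7$ we prove that a nonempty open set of embedded initial data, subject to no symmetry, becomes singular in finite time without losing embeddedness. The singularity is of Type II and is modelled on a minimal quadratic cone. For every $p$ and every $n\ge2$ we also construct embedded spheres that pinch in finite time through a catenoidal neck. In particular the triharmonic flow of embedded surfaces in $\R^3$ does form singularities. Both proofs propagate a Harnack inequality for the speed through all scales, using a blowup argument and a Liouville theorem for the linearised flow.
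\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected $n$-manifold, $n\ge2$, and let $p\ge1$ be an integer. A family of immersions $f:\Sigma\times[0,T)\to\R^{n+1}$, with images $M_t$, moves by the geometric polyharmonic heat flow of order $2p+2$ if
\begin{equation}\label{flow}\tag{GPHF}
\frac{\partial}{\partial t}f=-\big((-\Delta)^pH\big)\nu\,.
\end{equation}
Here $\nu$ is a unit normal, $H$ is the corresponding mean curvature and $\Delta$ is the Laplacian of the induced metric. The case $p=1$ is surface diffusion, and $p=2$ is the geometric triharmonic heat flow of McCoy, Parkins and Wheeler \cite{MPW}. Smooth initial data generate a unique maximal solution, which depends continuously on the data on compact time intervals (see for example \cite{MM}). We always write $T$ for the maximal time.

The behaviour near round spheres is well understood. A surface in $\R^3$ whose tracefree curvature $A^o$ is small in $L^2$ flows to a round sphere. This is due to Wheeler \cite{W12} for $p=1$, to McCoy, Parkins and Wheeler \cite{MPW} for $p=2$, and to McCoy, Parkins, Wheeler and Wheeler \cite{MPWW} for all $p$. The same papers show that curvature must concentrate if $T<\infty$. Two basic questions remain. Does this ever happen? If so, can it be avoided by perturbing the initial data?

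For surface diffusion in $\R^3$, self-similar pinchoff has long been predicted by numerical work \cite{BBW}. Wheeler \cite{W26} recently proved that it occurs, using a profile constructed with interval arithmetic. His solutions form a family of finite codimension among rotationally and reflection symmetric data. He leaves open both stability on an open set and stability under perturbations that break the symmetry. For $p\ge2$ we know of no singular solution in the literature in any dimension $n\ge2$.

Our main result is that, for every order, embedded solutions can develop singularities that no small perturbation removes. To state it, let $n\ge7$ and fix an area-minimising quadratic cone
\[
\bC=\{(x,x')\in\R^{n_1+1}\times\R^{n_2+1}:n_2|x|^2=n_1|x'|^2\},\qquad n_1+n_2=n-1\,.
\]
Such cones exist for every $n\ge7$; the Simons cone $n_1=n_2=3$ is the first example. Set
\[
\alpha=-\frac{n-2}{2}+\sqrt{\frac{(n-2)^2}{4}-(n-1)}\in[-2,-1)\,.
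\]

\begin{theorem}[Stable singularities]\label{Tstable}
Let $p\ge1$ and $n\ge7$. There is a set $\cU$ of closed connected embedded hypersurfaces of $\R^{n+1}$, open in the $C^\infty$ topology and meeting every isotopy class, such that every solution of \eqref{flow} with $M_0\in\cU$ has the following properties.
\begin{enumerate}
\item[(i)] $T<\infty$, and $M_t$ is embedded for all $t<T$.
\item[(ii)] Away from a single point $x_T$, the hypersurfaces $M_t$ converge smoothly as $t\nearrow T$ to an embedded hypersurface $M_T$. Every tangent cone of $M_T$ at $x_T$ is a rotation of $\bC$.
\item[(iii)] The curvature satisfies
\[
\max_{M_t}|A|=(T-t)^{-\frac1{1-\alpha}+o(1)}\,.
\]
After translation and magnification by $\max|A|$, the hypersurfaces $M_t$ subconverge smoothly to a rotated leaf of the Hardt--Simon foliation of $\bC$.
\item[(iv)] If $(n,p)\ne(7,1)$, then $H$ is bounded on $\Sigma\times[0,T)$.
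\end{enumerate}
Both $T$ and $x_T$ depend continuously on $M_0\in\cU$.
\end{theorem}

Since $\frac1{1-\alpha}\ge\frac13>\frac1{2p+2}$, these singularities are of Type II. The method also applies to the catenoid, at the price of imposing symmetry and tuning one parameter. This answers the first question in every dimension, and in particular in the setting of \cite{MPW,MPWW}.

\begin{theorem}[Singularities in every dimension]\label{Tneck}
Let $p\ge1$ and $n\ge2$. There is an $O(n)\times O(1)$-invariant embedded sphere in $\R^{n+1}$ whose flow \eqref{flow} remains embedded and has $T<\infty$. The flow converges smoothly away from the origin, and its mean curvature is bounded. Its waist radius is $\lambda(t)=(T-t)^{1+o(1)}$, and $\lambda(t)^{-1}M_t$ converges locally smoothly to a catenoid. If $n=2$ and $\delta>0$, the initial sphere can be chosen with
\[
\int_\Sigma|A^o|^2\,d\mu<8\pi+\delta\,.
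\]
\end{theorem}

Thus the smallness constants in the convergence theorems of \cite{MPW,MPWW} cannot exceed $8\pi$. We do not claim stability in Theorem \ref{Tneck}, and we do not settle the stability of the pinchoff in \cite{W26}.

The closest relatives of Theorem \ref{Tstable} are Vel\'azquez's solutions of the mean curvature flow, which is the case $p=0$ \cite{V}; see \cite{Liu} for compact examples. They have the same blowup limits, but they are obtained by tuning finitely many unstable modes. Generic singularities of the mean curvature flow are expected to be spherical or cylindrical \cite{CM}. For the corotational harmonic map heat flow in high dimensions, stable Type II blowup was proved by Ghoul, Ibrahim and Nguyen \cite{GIN}.

The difference between $p=0$ and $p\ge1$ can be seen from scaling. A hypersurface sliding through the Hardt--Simon foliation towards $\bC$ has speed comparable to $r^\alpha$ at distance $r$ from the vertex. This speed requires mean curvature of size about $r^{\alpha+2p}$, which is negligible compared with $|A|\approx r^{-1}$ exactly when $\alpha+2p+1>0$. That inequality fails for $p=0$ and holds for every $p\ge1$.

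Our proof works with the speed rather than with a graph function, and so needs no modulation of centre, rotation or scale. We assume a weak Harnack inequality for the speed across all scales. Every blowup is then a static minimal hypersurface, which is identified by the rigidity theorem of Simon and Solomon \cite{SS}. The normalised speed converges to an ancient solution of the linearised flow. A Liouville theorem shows that this solution is the positive Jacobi field, which improves the Harnack inequality and closes the argument. This way of improving an assumption by blowup follows the pattern of Perelman's canonical neighbourhood theorem \cite{P}. Blowup arguments with Liouville theorems on $\bC$ and its leaves were used by Stolarski \cite{St} to bound the mean curvature of Vel\'azquez's solutions. Here there is no parabolic maximum principle, and the main difficulty is to find the condition that the limit satisfies at the vertex.

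Sections 2 and 3 collect notation, facts about quadratic cones and local estimates. The Liouville theorem is proved in Section 4. Section 5 describes the initial data, Section 6 constructs the blowup, and Section 7 proves Theorem \ref{Tstable}. Theorem \ref{Tneck} is proved in Section 8.

\section{Preliminaries}

Our sign convention gives $H=n$ on the unit sphere with its outer normal. We write
\[
m=2p+2,\qquad h_k=(-\Delta)^kH,\qquad F=h_p,\qquad L=-\Delta-|A|^2,
\]
so that the flow is $\partial_tf=-F\nu$. The index form is
\[
Q(v,w)=\int\big(\ip{\nabla v,\nabla w}-|A|^2vw\big)\,d\mu,\qquad Q(v)=Q(v,v)\,.
\]
Area is non-increasing along the flow, since its derivative is $-\int H(-\Delta)^pH\,d\mu$. Dividing lengths by $R$ and times by $R^m$ preserves \eqref{flow} and multiplies $F$ by $R^{m-1}$.

Closed hypersurfaces are connected, oriented and a priori only immersed. We regard functions on $\Sigma$ as functions on $M_t$, and $y$ denotes the position vector. We write $X\approx Y$ if $X/Y$ lies between positive constants. A sequence \emph{subconverges} if each of its subsequences has a further subsequence that converges. Throughout, $\eps\in(0,\frac14]$ is fixed.

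\subsection*{The curvature scale}
With $l=(m+1)!$, put
\[
\cA=\Big(\sum_{k=0}^m|\nabla_{(k)}A|^{\frac{2l}{k+1}}\Big)^{\frac1{2l}}\,.
\]
This function scales like $|A|$ and is smooth where it is positive. A \emph{core point} $z$ of a hypersurface $M$ is a maximum point of $\cA$. We define
\[
\lambda=\frac1{\max\cA},\qquad \rho(y)=\inf_{x\in M}\big(\cA(x)^{-1}+|y-x|\big)\,.
\]
Then
\begin{equation}\label{rho}
\cA\le\rho^{-1}\quad\text{and}\quad\lambda\le\rho(y)\le\lambda+|y-z|\,.
\end{equation}
At an isolated singular point we set $\cA=\infty$.

\subsection*{Quadratic cones}
The following facts are in \cite{HS} and \cite[Proposition 2.7]{SS}; see also \cite[Section 2]{ES}. Each component of $\R^{n+1}\setminus\bC$ contains a smooth, complete, area-minimising hypersurface $S_\pm$, called a \emph{leaf}, whose dilates foliate that component. It is invariant under $O(n_1+1)\times O(n_2+1)$ and can be oriented so that $\ip{y,\nu}>0$. Outside a ball it is the normal graph over $\bC$ of a function $c|y|^\alpha(1+o(1))$ with $c\ne0$, and this expansion may be differentiated. Hence the Jacobi field $\ip{y,\nu}$ is comparable to $|y|^\alpha$. Finally, all Jacobi fields on the link of $\bC$ come from rotations.

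Let $\cC$ be the compact set of images of $\bC$ under $O(n+1)$. A \emph{model} $N$ with \emph{centre} $o$ is the image of $\bC$, or of a dilate of $S_\pm$, under a rigid motion taking $0$ to $o$. On a model we put $r=|y-o|$. We orient smooth models so that $\ip{y-o,\nu}>0$, and we allow cones either orientation. Each model carries a positive Jacobi field $\Phi$, equal to $\ip{y-o,\nu}$ on a smooth model and to $r^\alpha$ on a cone. Since $\cA\le C/r$, there is a constant $K_1$ such that, uniformly over all models,
\begin{equation}\label{model}
\rho\approx r\quad\text{and}\quad\sup\rho^{-\alpha}\Phi\le\tfrac12K_1\inf\rho^{-\alpha}\Phi\,.
\end{equation}
\emph{Convergence to a model} means convergence as varifolds, together with smooth convergence of multiplicity one on compact sets that avoid the vertex, if there is one. It implies locally uniform convergence of $\rho$.

Fix a metric inducing weak convergence of varifolds, and let $d(V)$ be the distance from $V$ to $\cC$.

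\begin{lemma}\label{Lrigid}
\textup{(a)} A stationary integral varifold $N$ in $\R^{n+1}$ that has a tangent cone at infinity in $\cC$ is a model.

\textup{(b)} There is $d_0>0$ such that every stationary integral cone $V$ with $d(V)\le d_0$ belongs to $\cC$.
\end{lemma}

\begin{proof}
Part (a) is the theorem of Simon and Solomon \cite{SS}. In this generality it follows from \cite[Theorem 3.1]{ES}, which implies the following. If stationary integral varifolds $V_i$ converge to $\bC$, then for large $i$ the support of $V_i$ in $B_{1/2}$ is the graph of a function $w_i$ over a model, and $\sup(r^{-1}|w_i|+|\nabla w_i|)\to0$. Apply this to blowdowns of $N$ and scale back. If the centres and dilation factors of the resulting models are bounded along a subsequence, then $N$ is supported on their limit, and it has multiplicity one by the constancy theorem. Otherwise the support of $N$ is, in every ball, a graph of arbitrarily small slope over a hyperplane. It is then flat, which is impossible.

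In (b), Allard's theorem \cite{Al} shows that the link of $V$ is smoothly close to a rotated link of $\bC$. Since all Jacobi fields on that link come from rotations, the implicit function theorem shows that the nearby minimal hypersurfaces of the sphere are its rotations.
\end{proof}

\section{Evolution equations and local estimates}

The standard variation formulae for the velocity $-F\nu$ are
\[
\partial_tg=-2FA,\qquad\partial_t\,d\mu=-HF\,d\mu,\qquad\partial_t\nu=\nabla F,\qquad\partial_tH=-LF,
\]
and $\partial_t\Delta w=\Delta\partial_tw+E_Fw$, where
\begin{equation}\label{EF}
E_Fw=2F\ip{A,\nabla_{(2)}w}+2A(\nabla F,\nabla w)+F\ip{\nabla H,\nabla w}-H\ip{\nabla F,\nabla w}\,.
\end{equation}
By induction on $k$,
\begin{equation}\label{hk}
\partial_th_k=-(-\Delta)^kLF-\sum_{i=0}^{k-1}(-\Delta)^{k-1-i}E_Fh_i\,.
\end{equation}
We regard the sum as a linear operator of lower order acting on $F$. Its coefficients vanish on a minimal hypersurface. For $k=p$, equation \eqref{hk} is thus a linear homogeneous parabolic equation for $F$.

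\begin{lemma}[Interior estimates]\label{Lint}
Let $y\in M_t$. Suppose that $\cA\le R^{-1}$ and $|F|\le\Gamma$ on $M_s\cap B_R(y)$ for all $s\in[0,t]$ with $s\ge t-R^m$. Then at $(y,t)$
\[
R^{k+1}|\nabla_{(k)}A|\le C_k,\qquad R^k|\nabla_{(k)}F|\le C_k\Gamma\,.
\]
If $t\ge R^m$, then $C_k=C_k(n,p)$. Otherwise $C_k$ depends also on bounds for $R^{i+1}|\nabla_{(i)}A|$ and $\Gamma^{-1}R^i|\nabla_{(i)}F|$ on $M_0\cap B_R(y)$.
\end{lemma}

\begin{proof}
Let $R=1$. The position, normal and metric change at a bounded rate. So on a backward cylinder of definite size, truncated at time zero, the sheet through $y$ is the graph of a function $w$ of bounded gradient. Both $\partial_tw$ and the spatial derivatives of $w$ up to order $m+2$ are bounded. The function $w$ solves a uniformly parabolic equation
\[
\partial_tw+a(Dw)\cdot D^mw=b(Dw,\dots,D^{m-1}w),
\]
whose coefficients are H\"older continuous by interpolation. Local Schauder estimates \cite{Ei}, applied repeatedly, bound all derivatives of $w$. Applied to \eqref{hk} with $k=p$, they then give the bounds for $F$.
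\end{proof}

In particular, if $T<\infty$ then $\cA$ is unbounded, because otherwise the flow would converge smoothly and could be continued.

\begin{lemma}\label{Lbar}
Let $n\ge7$, and let $\Omega$ be a compact domain in a hypersurface with core point $z$. Suppose that $|y-z|\le2K\rho$, $\rho\le K$ and $|H||y-z|\le1$ on $\Omega$. If $|\Delta w|\le\rho^{-2-\beta}$ on $\Omega$, where $\beta\in(-2,4)\setminus\{0\}$, then
\[
|w|\le\sup_{\partial\Omega}|w|+C(K,\beta)\big(1+\rho^{-\beta}\big)\,.
\]
\end{lemma}

\begin{proof}
Let $q=|y-z|^2+\lambda^2\approx\rho^2$. Then $\Delta q=2n-2H\ip{y-z,\nu}\ge2n-2$ and $|\nabla q|^2\le4q$. Therefore
\[
-\Delta\big(\beta^{-1}q^{-\beta/2}\big)\ge(n-3-\beta)\,q^{-\beta/2-1}\,.
\]
As $n-3-\beta>0$, the claim follows from the maximum principle applied to $\pm w-C\beta^{-1}q^{-\beta/2}$.
\end{proof}

For points $P$ and $P'$ of a flow, at times $t$ and $t'$, define the scale-invariant quantity
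\[
D(P,P')=\frac{\max\{\rho(P),\rho(P'),|t-t'|^{1/m}\}^2}{\rho(P)\rho(P')}\ge1\,.
\]
The next lemma turns a local Harnack inequality into a global one.

\begin{lemma}\label{Lchain}
Let $X$ be connected and let $J$ be an interval of length at most $r_1^m$. Let $\rho$ and $u$ be positive continuous functions on $X\times J$, such that at each time $\rho\ge r_1$ somewhere. Suppose that $C_1^{-1}\le u\le C_1$ where $\rho\ge r_1$, and that for some $\Lambda>1$
\[
u(P)\le\Lambda^\eps u(P')\quad\text{whenever }\rho(P),\rho(P')\le r_1\text{ and }D(P,P')\le\Lambda\,.
\]
Then $u(P)\le C_1^2\Lambda^{3\eps}D(P,P')^\eps u(P')$ for all $P$ and $P'$.
\end{lemma}

\begin{proof}
Let $R=\min\{r_1,\max\{\rho(P),\rho(P'),|t-t'|^{1/m}\}\}$. If $\rho(P)<R$, pass from $P$ to a point at the same time with $\rho=R$, multiplying $\rho$ by at most $\Lambda$ at each step. This changes $u$ by a factor at most $(\Lambda R/\rho(P))^\eps$. Do the same for $P'$. If $R<r_1$, the two resulting points have $D=1$. If $R=r_1$, both have $\rho\ge r_1$. Multiplying the factors gives the claim.
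\end{proof}

\section{A Liouville theorem for the linearised flow}

In this section $N$ is either a model or the catenoid $\Cat\subset\R^{n+1}$, $n\ge2$, of waist radius one. On the catenoid we put $\alpha=0$, $r=|y|$ and $\Phi=\ip{y,\nu}$, with $\nu$ pointing away from the axis. An \emph{ancient solution} is a smooth function $v$ on $N_{\mathrm{reg}}\times(-\infty,0]$ such that
\begin{equation}\label{anc}
\partial_sv+(-\Delta)^pLv=0,\qquad|v|\le C(1+|s|)^\eps\,r^\alpha\max\{r,r^{-1}\}^\eps\,.
\end{equation}
If $N$ is a cone, we require in addition the \emph{vertex condition}: for each $S>0$,
\begin{equation}\label{vertex}
\Big|\int_{s_1}^{s_2}(-\Delta)^kLv\,ds\Big|\le C_S\,r^{-\eps}\qquad\text{for }0\le k<p,\ \ r<1,\ \ -S\le s_1<s_2\le0\,.
\end{equation}
A \emph{mollification} of $v$ is a function $\int\psi(\tau)v(\cdot,s-\tau)\,d\tau$ with $\psi\in C_c^\infty(0,\infty)$. The following lemma is a logarithmic convexity argument in the style of Agmon and Nirenberg \cite{AN}.

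\begin{lemma}\label{Lenergy}
Let $v$ be an ancient solution if $N$ is smooth, and a mollification of one if $N$ is a cone. Then either $v$ is independent of $s$ and $Lv=0$, or $Q(\partial_s^{n+1}v(\cdot,s))<0$ for all $s\le0$.
\end{lemma}

\begin{proof}
Put $w_k=\partial_s^kv$. Interior estimates on cylinders of size comparable to $r$ give, for $r\ge1$,
\begin{equation}\label{decay}
|\nabla_{(i)}w_k|\le C(1+|s|)^\eps\,r^{\alpha+(m+1)\eps-i-mk}\,.
\end{equation}
For $k\ge n$ this removes all boundary terms at infinity below.

On a cone, each $w_k$ is again a mollification. Near the vertex we therefore have $|w_k|+r|\nabla w_k|\le C(1+|s|)^\eps r^{\alpha-\eps}$. By \eqref{vertex}, $(-\Delta)^iLw_k=O(r^{-\eps})$ for $i<p$. Also $(-\Delta)^pLw_k=-w_{k+1}=O(r^{-2-\eps})$, so elliptic estimates give $\nabla(-\Delta)^iLw_k=O(r^{-1-\eps})$ for $i<p$. Since $2(\alpha-\eps)+n-2>0$, all the integrals below converge and there are no boundary terms at the vertex.

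For $i,j\ge n$ we thus have
\[
-Q(w_i,w_{j+1})=\int_NLw_i\,(-\Delta)^pLw_j\,d\mu\,.
\]
After $p$ integrations by parts, the right-hand side is a symmetric positive semidefinite form in $w_i$ and $w_j$. As $Q$ is symmetric too, the common value depends only on $i+j$. Call it $e_{i+j}(s)$. Differentiating the left-hand side gives $e_k'=2e_{k+1}$. By the Cauchy--Schwarz inequality, $(e_{2k}')^2\le e_{2k}e_{2k}''$ for $k\ge n$. So $e_{2k}$ either vanishes identically or is positive and log-convex. It grows at most polynomially as $s\to-\infty$, and is therefore non-decreasing.

In particular $Q(w_{n+1})=-\frac12e_{2n}'\le0$. Suppose that equality holds at $s_1$. By convexity $e_{2n}$ is constant on $(-\infty,s_1]$. So $e_{2n+2}$ vanishes there, and hence everywhere. It follows that $w_{n+2}=-(-\Delta)^pLw_{n+1}=0$. Thus $v$ is a polynomial in $s$, and \eqref{anc} makes it independent of $s$.

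Now $(-\Delta)^{p-1}Lv$ is harmonic and tends to zero at infinity. On a cone it is $O(r^{-\eps})$ at the vertex, and $r^{-1}$ is superharmonic. In all cases it vanishes by the maximum principle. Repeating this step gives $Lv=0$.
\end{proof}

\begin{theorem}[Liouville theorem]\label{TLiou}
\textup{(a)} On a model, every nonnegative ancient solution is a constant multiple of $\Phi$.

\textup{(b)} There are $\omega>0$ and a function $\varphi$ on $\Cat$, decaying with all derivatives faster than any power of $r$, such that the $O(n)\times O(1)$-invariant ancient solutions on $\Cat$ are exactly the functions $c_0\Phi+c_1e^{\omega s}\varphi$.
\end{theorem}

In (b) we allow $\varphi=0$, as we shall not need to exclude it.

\begin{proof}
(a) Models are stable, so $Q\ge0$ on the functions that occur in Lemma \ref{Lenergy}. Applying the lemma to $v$, or to all its mollifications, shows that $v$ is a Jacobi field independent of $s$.

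On a cone, expand $v$ in eigenfunctions of the Laplacian of the link. An eigenvalue $\mu$ contributes the powers $r^\gamma$ with $\gamma(\gamma+n-2)=\mu-(n-1)$. For $\mu=0$ the exponents are $\alpha$ and $2-n-\alpha\le\alpha-1$. All other eigenvalues satisfy $\mu\ge n-1$, and give $\gamma\ge0$ or $\gamma\le2-n$. Only $r^\alpha$ is compatible with \eqref{anc}.

On a smooth model, $w=v/\Phi-\inf(v/\Phi)$ solves $\operatorname{div}(\Phi^2\nabla w)=0$. By the minimum principle, the minimum of $w$ on $\{r=R\}$ tends to zero as $R\to\infty$. These sets are connected and have uniformly bounded geometry after scaling. By Harnack's inequality the maximum on $\{r=R\}$ also tends to zero, and so $w=0$.

(b) Let $\mathcal N$ be the space of invariant ancient solutions. By uniqueness for ordinary differential equations, the invariant Jacobi fields are the multiples of $\Phi$. Each open half of $\Cat$ carries the positive Jacobi field $|\ip{\nu,e_{n+1}}|$, so $Q\ge0$ on decaying functions that vanish on the waist. By Lemma \ref{Lenergy}, the linear functional that evaluates $\partial_s^{n+1}v$ on the waist at $s=0$ has kernel $\R\Phi$. Hence $\dim\mathcal N\le2$.

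If the dimension is one, take $\varphi=0$. Otherwise, by \eqref{decay}, $\partial_s$ maps $\mathcal N$ to itself with kernel $\R\Phi$. It is not nilpotent, since polynomial solutions are independent of $s$. So it has an eigenvector $e^{\omega s}\varphi$ with $\omega\ne0$. The bound in \eqref{anc} gives $\omega>0$, and \eqref{decay} for large $k$ gives the decay.
\end{proof}

\section{Collapsing sequences}

In Sections 5 to 7 we assume $n\ge7$. Let $M_j$ be closed hypersurfaces in a fixed ball, with core points $z_j$. We call the sequence \emph{collapsing}, with limit $M_*$, if the following two conditions hold.
\begin{enumerate}
\item[(C1)] We have $\lambda_j\to0$ and $z_j\to x_*$. The $M_j$ converge to $M_*$ as varifolds, and smoothly with multiplicity one away from $x_*$. Here $M_*\setminus\{x_*\}$ is a smooth embedded hypersurface, on which $F\ne0$ near $x_*$.
\item[(C2)] Whenever $R_j\to0$ and $R_j\ge\lambda_j$, the hypersurfaces $R_j^{-1}(M_j-z_j)$ subconverge to a model, and positive multiples of their vector fields $F\nu$ converge smoothly to $\Phi\nu$ on its regular part.
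\end{enumerate}

Given $R_k\to0$, we may apply (C2) along a rapidly increasing sequence $j(k)$. Because $F\neq0$ on $M_*$ near $x_*$, this shows that
\begin{equation}\label{Mstar}
R_k^{-1}(M_*-x_*)\text{ subconverges to a cone in }\cC,\text{ and multiples of }F\text{ converge to }\Phi\,.
\end{equation}
In particular $\rho\approx|y-x_*|$ on $M_*$. Fix $r_*=r_*(M_*)>0$ such that $F\ne0$ on $M_*\cap\{0<\rho\le2r_*\}$. On any hypersurface we now set
\begin{equation}\label{u}
u=\rho^{-\alpha}|F|+(\rho-r_*)_+\,.
\end{equation}
This function is positive on $M_*\setminus\{x_*\}$.

\begin{lemma}\label{Lcoll}
A collapsing sequence has the following properties for large $j$, with constants independent of $j$.
\begin{enumerate}
\item[(a)] We have $\rho\approx\lambda_j+|y-z_j|$, $u>0$, and
\begin{equation}\label{bounds}
|\nabla_{(k)}A|\le C_k\rho^{-k-1},\qquad|\nabla_{(k)}F|\le C_k\rho^{\alpha-k}u\qquad(k\ge0)\,.
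\end{equation}
\item[(b)] For some $c=c(M_*)>0$ and all $y\in M_j$, the part of $M_j$ in $B_{c\rho(y)}(y)$ is a single graphical sheet. In particular $M_j$ is embedded.
\item[(c)] Under \eqref{flow}, $\lambda_j^2\,\partial_t\cA\approx|F|$ at every core point of $M_j$.
\item[(d)] There are $C^\infty$ neighbourhoods $\mathcal V_j$ of $M_j$ such that every sequence $M_i'\in\mathcal V_{j(i)}$ with $j(i)\to\infty$ is collapsing with limit $M_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any points $y_j\in M_j$. Along a subsequence they converge either to a point of $M_*\setminus\{x_*\}$ or, after rescaling by $R_j=\lambda_j+|y_j-z_j|\to0$, to a regular point of a model. Parts (a) and (b) follow by contradiction. By (a), the definition of a collapsing sequence does not depend on the choice of core points.

The derivative $\partial_t\cA$ is a linear differential expression in $F$. On a smooth model, $-\Phi\nu$ is the normal velocity of the homothety $o+e^{-t}(N-o)$. At a core point $\nabla\cA=0$, so this velocity gives $\partial_t\cA=\cA$ there. Part (c) now follows from (C2) with $R_j=\lambda_j$.

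For (d), magnify by $\lambda_j^{-1}$. Let $\mathcal V_j$ consist of the graphs over $M_j$ with $C^j$ norm less than $1/j$ for which the ratio of the two speeds is within $1/j$ of $1$ in $C^j$ on $\{\rho\le r_*\}$. By (a), their core points lie within $C\lambda_j$ of $z_j$ in the original scale. So (C1) and (C2) are inherited.
\end{proof}

\begin{proposition}\label{Pexist}
Every isotopy class of closed connected embedded hypersurfaces contains a collapsing sequence.
\end{proposition}

\begin{proof}
For small $\sigma>0$ consider $\sigma S_+$ with its Jacobi field $\Phi_\sigma=\sigma^{\alpha-1}\ip{y,\nu}\approx r^\alpha$. All constants in this proof are independent of $\sigma$. Invariant functions depend only on the arclength $\xi\ge0$ of the profile curve. We have $r\approx\sigma+\xi$, and the volume element is $J\,d\xi$ with $J\approx(\sigma+\xi)^{n_1}\xi^{n_2}$, up to exchanging $n_1$ and $n_2$. The equations $-\Delta w=g$ and $Lw=g$ read
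\[
-(Jw')'=Jg\qquad\text{and}\qquad-\big(J\Phi_\sigma^2(w/\Phi_\sigma)'\big)'=J\Phi_\sigma g\,.
\]
If $|g|\le r^\gamma$ with $\gamma>-2$, integration from $\xi=0$ gives a smooth solution of either equation with $|w|\le Cr^{\gamma+2}$. If $\gamma=-2$, the smooth solution of the first equation that vanishes at $\xi=1$ is $O(1+|\log r|)$.

Starting from $g=\Phi_\sigma$, solve the first equation $p$ times and then the second once. Using also Schauder estimates, we obtain on $\{r\le1\}$ a function $w$ with
\[
(-\Delta)^pLw=\Phi_\sigma,\qquad|\nabla_{(k)}w|\le C_kr^{1+\vartheta-k},\qquad\vartheta=\alpha+m-\tfrac54\ge\tfrac34\,.
\]
For a small fixed $r_0$, the normal graph of $w$ over $\{r\le r_0\}$ is embedded. The linearisation of $F$ at a minimal hypersurface is $(-\Delta)^pL$, and the quadratic remainder is $O(r^{2\vartheta+1-m})$. Since $2\vartheta+1-m\ge\alpha+\frac12$, the graph satisfies
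\begin{equation}\label{initial}
|\nabla_{(k)}(F-\Phi_\sigma)|\le C_kr^{\alpha+\frac12-k}\,.
\end{equation}

In $\{r_0/2\le r\le r_0\}$, use a cutoff function to join the graph to $\bC$. Continue the profile curve outside $B_{r_0}$ by a fixed embedded arc that closes up smoothly on the other coordinate axis. The result is an embedded sphere, isotopic to a round one. Along a sequence $\sigma_j\to0$ these spheres converge smoothly away from the origin, and $\lambda_j\approx\sigma_j$. Conditions (C1) and (C2) follow from $\vartheta>0$ and \eqref{initial}. For any other isotopy class, form the connected sum with a fixed hypersurface along a fixed tube outside $B_{r_0}$.
\end{proof}

\section{Construction of the blowup}

Fix $r_*>0$ and define $u$ by \eqref{u}. For $K\ge1$ we consider the following conditions on a flow. They are imposed for all points $P$ and $P'$, with positions $y,y'$ and times $t,t'$ in a given interval.
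\begin{enumerate}
\item[(E1)] $|y-y'|\le K\big(\rho(P)+\rho(P')+|t-t'|^{1/m}\big)$.
\item[(E2)] $|H|\le K\rho^{-1/2}$.
\item[(E3)] $0<u(P)\le KD(P,P')^\eps u(P')$.
\item[(E4)] $\lambda(t)$ is non-increasing.
\end{enumerate}
In this section all flows satisfy these conditions with a common $K$, have uniformly bounded area, and satisfy \eqref{bounds} at $t=0$ with common constants. We write $z(t)$ for a core point of $M_t$. By (E1), $|y-z(t)|\le2K\rho$ on $M_t$.

\begin{lemma}\label{Lall}
The estimates \eqref{bounds} hold at all times, with uniform constants.
\end{lemma}

\begin{proof}
Let $P$ have position $y$ and time $t$, and put $R=\rho(P)$ and $c=1/(8K)$. We claim that $\rho\ge cR$ on $M_s\cap B_{cR}(y)$ for $0\le t-s\le(cR)^m$. If $cR\le\lambda(t)$, this follows from (E4). Otherwise $|y-z(t)|\ge7R/8$ by \eqref{rho}. Comparing a point of the cylinder with $z(t)$ in (E1) then gives $3R/4\le K\rho+R/4$, which proves the claim.

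For $P'$ in this cylinder, $D(P,P')\le C\rho(P')/R$. Since $\alpha+\eps<0$, condition (E3) gives
\[
|F(P')|\le\rho(P')^\alpha u(P')\le CR^\alpha u(P)\,.
\]
Now apply Lemma \ref{Lint}.
\end{proof}

By (E1) and (E2), $|H|\le C|y-z(t)|^{-1/2}$. The monotonicity formula \cite{Al} therefore shows that
\begin{equation}\label{mono}
R\mapsto e^{C\sqrt R}R^{-n}\,|M_t\cap B_R(z(t))|\quad\text{is non-decreasing.}
\end{equation}
For $R\le1$, the area in $B_R(z(t))$ is thus at most $CR^n$, and the integral of $|H|$ over this ball is at most $CR^{n-1/2}$.

\begin{lemma}\label{Lslice}
Let $M_j$ be time slices of such flows. Let $R_j\to0$ with $\liminf R_j/\lambda_j>0$. Then $R_j^{-1}(M_j-z_j)$ subconverges to a stationary integral varifold $N$ with bounded area ratios.
\begin{enumerate}
\item[(a)] If $N$ has a tangent cone at infinity in $\cC$, then $N$ is a model, and the convergence is convergence to a model. If moreover $R_j/\lambda_j\to\infty$, then $N\in\cC$.
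\item[(b)] The hypothesis of \textup{(a)} holds if $M_j$ satisfies \textup{(C1)} and every tangent cone of $M_*$ at $x_*$ lies in $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from the bounds above and Allard's compactness theorem.

(a) By Lemma \ref{Lrigid}, $N$ is a model. By Lemma \ref{Lall} the convergence is smooth away from the origin, and it is smooth everywhere if $R_j/\lambda_j$ is bounded. Suppose that $R_j/\lambda_j\to\infty$ and that the origin is not a vertex of $N$. Then $N$ has density at most one there. By \eqref{mono}, a smooth limit of $\lambda_j^{-1}(M_j-z_j)$ has all area ratios about the origin at most one, and so it is a hyperplane. This is impossible, since it has $\cA(0)=1$.

(b) By a diagonal argument, a tangent cone at infinity of $N$ is itself a limit at scales $R_j'\to0$ with $R_j'/\lambda_j\to\infty$. So it suffices to show that $N\in\cC$ when $R_j/\lambda_j\to\infty$.

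Put $d_j(R)=d(R^{-1}(M_j-z_j))$, and define $d_*(R)$ in the same way from $M_*$ and $x_*$. These functions are continuous, $d_j\to d_*$ locally uniformly on $(0,\infty)$, and $d_*(R)\to0$ as $R\to0$. Suppose that $d_j(R_j)\ge d_1$ along a subsequence, where $0<d_1\le d_0$. Choose $\bar R$ with $d_*<d_1/2$ on $(0,\bar R]$. Let $R_j''$ be the largest $R\le\bar R$ with $d_j(R)\ge d_1$. Then $R_j\le R_j''\to0$. A limit $N''$ at scale $R_j''$ has $d(N'')=d_1$ and $d(N''/R)\le d_1$ for all $R\ge1$. By Lemma \ref{Lrigid}(b), its tangent cones at infinity lie in $\cC$. Part (a) gives $N''\in\cC$, which contradicts $d(N'')=d_1$.
\end{proof}

The next result is the central step of the paper.

\begin{proposition}[Blowup]\label{Pblow}
Let $f_j$ be such flows on $[0,t_j]$. Suppose that the slices at time $t_j$ satisfy \textup{(C1)}, and that every tangent cone of $M_*$ at $x_*$ lies in $\cC$. Let $R_j\to0$ with $R_j\ge\lambda_j(t_j)$. Assume either that $R_j^{-m}t_j\to\infty$, or that the initial hypersurfaces form a collapsing sequence. Then the flows
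\[
\tilde f_j(\cdot,s)=R_j^{-1}\big(f_j(\cdot,t_j+R_j^ms)-z_j(t_j)\big),\qquad-R_j^{-m}t_j\le s\le0,
\]
subconverge, locally uniformly in $s$, to a model $N$ that does not depend on $s$. Moreover, there are constants $c_j>0$ such that $c_jF\nu\to\Phi\nu$ locally smoothly in space and time on the regular part of $N$.
\end{proposition}

\begin{proof}
All quantities below refer to $\tilde f_j$. We may assume that the time intervals converge to an interval $I$, which may be unbounded or a single point.

\emph{Step 1: the limit is static.} By Lemma \ref{Lslice}, the slices at $s=0$ converge to a model $N$. Choose a point $P_j$ at $s=0$ with $\rho(P_j)=1$, and put $\delta_j=|F(P_j)|>0$. Since $N$ is minimal, $\delta_j\to0$. By (E3) and Lemma \ref{Lall},
\begin{equation}\label{Fj}
|\nabla_{(k)}F|\le C_k\delta_j(1+|s|)^\eps\rho^{\alpha-k}\max\{\rho,\rho^{-1}\}^\eps\,.
\end{equation}
Let $s_j\in[-S,0]$. By (E1), during $[s_j,0]$ we have $\rho\ge1$ outside a ball that depends only on $K$ and $S$. The speed tends to zero there, so outside a slightly larger ball the slices at $s_j$ also converge to $N$. As $N$ is not flat, $\lambda(s_j)$ is bounded. By (E1), $z(s_j)$ is bounded too. Lemma \ref{Lslice}(a) shows that these slices subconverge to a model. That model agrees with $N$ outside a ball, so it equals $N$ by analytic continuation.

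\emph{Step 2: the normalised speed.} By \eqref{Fj} and \eqref{hk}, $F/\delta_j$ subconverges smoothly on $N_{\mathrm{reg}}\times I$ to a function $v$ satisfying \eqref{anc}, and
\begin{equation}\label{hklim}
\delta_j^{-1}\partial_sh_k\to-(-\Delta)^kLv\,.
\end{equation}
Applying (E3) with the two points exchanged shows that $v$ vanishes nowhere.

\emph{Step 3: the vertex condition.} Suppose that $N$ is a cone. Its vertex is then the origin. We prove \eqref{vertex} for $s_1,s_2\in I\cap[-S,0]$, with constants depending on $S$. The functions $h_k$ need not be $O(\delta_j)$, and the core may change rapidly, so we first split off the polyharmonic part of $h_k$.

Let $\Omega\subset\Sigma$ be the time-independent set on which $|\tilde f_j(\cdot,0)|\le1$. The speed tends to zero on annuli. So the image of $\Omega$ stays in $B_2$, and its boundary stays smoothly close to $N\cap\partial B_1$. By (E2), $|H||y-z(s)|\le CR_j^{1/2}$ on $\Omega$. Hence Lemma \ref{Lbar} applies at every time, with uniform constants.

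At each time define $b_p=0$ and, for $k=p-1,\dots,0$,
\[
-\Delta b_k=b_{k+1}\ \text{ in }\Omega,\qquad b_k=h_k\ \text{ on }\partial\Omega\,.
\]
The functions $a_k=h_k-b_k$ satisfy $-\Delta a_k=a_{k+1}$ with zero boundary values for $k<p$, and $|a_p|=|F|\le C\delta_j\rho^{-2-\eps}$. Lemma \ref{Lbar} with $\beta=\eps$, used $p$ times, gives
\begin{equation}\label{ak}
|a_k|\le C\delta_j\rho^{-\eps}\qquad(k<p)\,.
\end{equation}
Near $\partial\Omega$ the functions $h_k$ tend smoothly to zero. Lemma \ref{Lbar} with $\beta=-1$ and Schauder estimates therefore give
\[
|b_k|+\rho|\nabla b_k|+\rho^2|\nabla_{(2)}b_k|=o(1)\quad\text{uniformly on }\Omega\,.
\]
Now differentiate the equation for $b_k$ in time:
\[
-\Delta\,\partial_sb_k=\partial_sb_{k+1}+E_Fb_k\,.
\]
By \eqref{EF}, \eqref{Fj} and $\alpha\ge-2$, we have $|E_Fb_k|\le o(\delta_j)\rho^{-5-\eps}$. On $\partial\Omega$ we have $\partial_sb_k=\partial_sh_k=O(\delta_j)$, by \eqref{hklim}. We apply Lemma \ref{Lbar} inductively, with $\beta=-1$ for the bounded part of the right-hand side and $\beta=3+\eps$ for the rest. This yields
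\[
|\partial_sb_k|\le C\delta_j+o(\delta_j)\rho^{-3-\eps}\,.
\]
Together with \eqref{ak}, it shows that on compact subsets of $B_1\setminus\{0\}$
\[
\delta_j^{-1}|h_k(\cdot,s_2)-h_k(\cdot,s_1)|\le C|y|^{-\eps}+o(1)\qquad(k<p)\,.
\]
By \eqref{hklim}, the limit of this inequality is \eqref{vertex}.

\emph{Step 4: conclusion.} If $I$ is bounded, the initial data are collapsing, and by (C2) the function $v$ is a multiple of $\Phi$ at the left endpoint of $I$. All its time derivatives vanish there, so we may extend it smoothly backwards, independently of $s$. In every case $v$ is an ancient solution of one sign. By Theorem \ref{TLiou}, $v=c\Phi$ with $c\ne0$.

On a cone we choose the orientation so that $c>0$. On a smooth model, the proof of Lemma \ref{Lcoll}(c) shows that $\partial_s\cA$ has the sign of $c$ at the core points of the slice $s=0$. This derivative is nonnegative, by (E4) if $t_j>0$ and by Lemma \ref{Lcoll}(c) if $t_j=0$. Hence $c>0$.
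\end{proof}

\section{Proof of the stability theorem}

We first show that the conclusion of Proposition \ref{Pblow} returns the conditions (E1)--(E3), with a constant that does not depend on $K$.

\begin{proposition}\label{Pimp}
Let $f_j$ be flows on $[0,\tau_j]$, where $0\le\tau_j\to0$. Suppose that, for every choice of $t_j\in[0,\tau_j]$, the slices at $t_j$ satisfy \textup{(C1)} with the same limit $M_*$, and the conclusion of Proposition \ref{Pblow} holds whenever $\lambda_j(t_j)\le R_j\to0$. Then for large $j$ the conditions \textup{(E1)--(E3)} hold on $[0,\tau_j]$, with $r_*=r_*(M_*)$ and a constant $K_*=K_*(M_*,\eps)$.
\end{proposition}

For $\tau_j=0$ the hypothesis says exactly that the sequence is collapsing.

\begin{proof}
\emph{Condition} (E1). Choose $K_*>2$ so large that $|y-o|\le\frac12K_*\rho(y)$ on every model and $|y-x_*|\le\frac12K_*\rho(y)$ on $M_*$. Suppose that points with positions $y_j,y_j'$ and times $t_j\ge t_j'$ violate (E1) with this constant. Put
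\[
R_j=\max\{|y_j-z_j(t_j)|,\,|y_j'-z_j(t_j)|\}\,.
\]
Then $R_j\ge\frac12|y_j-y_j'|\ge\lambda_j(t_j)+|t_j-t_j'|^{1/m}$. If $R_j\to0$, the blowup gives points $y,y'$ of a model with $\max\{|y|,|y'|\}=1$ and $|y-y'|\ge2(|y-o|+|y'-o|)$. This forces $y=y'=o$. The model is then a cone, so its vertex $o$ is the origin, a contradiction. If $R_j$ stays away from zero along a subsequence, we obtain the same contradiction on $M_*$.

\emph{Condition} (E3). Choose $\Lambda$ with $\Lambda^\eps\ge K_1$. By \eqref{Mstar} and \eqref{model}, there is a small $r_1\in(0,r_*)$, depending only on $M_*$ and $\eps$, such that on $M_*$
\[
u(P)<K_1u(P')\quad\text{whenever }\rho(P),\rho(P')\le r_1\text{ and }D(P,P')\le\Lambda\,.
\]
The same holds along $f_j$ for large $j$. Indeed, a sequence of violating pairs would subconverge either to a pair on $M_*\setminus\{x_*\}$ or, after rescaling, to a pair on a static model with speed $\Phi$. The latter is excluded by \eqref{model}. On $\{\rho\ge r_1\}$ the function $u$ converges uniformly to its values on $M_*$. Lemma \ref{Lchain} now gives (E3), with a constant depending only on $M_*$ and $\eps$.

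\emph{Condition} (E2). By (E3), $|F|\le C\rho^{\alpha-\eps}\le C\rho^{-2-\eps}$. Since all blowups are minimal, there is $r_2>0$ such that $|H||y-z_j(t)|\le1$ in $B_{r_2}(z_j(t))$ for large $j$ and all $t$. Outside this ball the $h_k$ are uniformly bounded. Using Lemma \ref{Lbar} $p$ times gives
\begin{equation}\label{Hb}
|h_k|\le C\rho^{-\eps}\qquad(k<p),
\end{equation}
where $C$ may depend on the sequence. Since $\eps<\frac12$, it follows that $\rho^{1/2}|H|$ is uniformly small where $\rho$ is small. Elsewhere it converges to its values on $M_*$. So (E2) holds for large $j$ with the finite constant $1+\sup_{M_*}\rho^{1/2}|H|$.
\end{proof}

We say that a maximal solution \emph{collapses} if $T<\infty$, all the $M_t$ are embedded, and $M_{t_k}$ is a collapsing sequence whenever $t_k\nearrow T$. Interlacing two sequences of times shows that the limit $M_T$ and its singular point $x_T$ are then unique.

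\begin{proposition}\label{Pmain}
Let $M_j$ be a collapsing sequence. For large $j$ the solution starting from $M_j$ collapses. Its maximal time $T_j$ tends to zero, and its singular point tends to $x_*$.
\end{proposition}

\begin{proof}
\emph{Step 1: the conditions persist.} By Proposition \ref{Pimp}, (E1)--(E3) hold at $t=0$ with constant $K_*$. Let $\tau_j$ be the supremum of those $\tau<\min\{T_j,\lambda_j(0)\}$ for which (E1)--(E4) hold on $[0,\tau]$ with $K=2K_*$. By continuity they hold on $J_j=[0,\tau_j]\cap[0,T_j)$. Note that $\tau_j\to0$.

Let $t_j\in J_j$. By (E1) and (E4), $\lambda_j(t_j)\to0$ and $z_j(t_j)\to x_*$. Away from $x_*$, condition (E1) bounds $\rho$ from below. There Lemma \ref{Lall} bounds the speed and all derivatives of the curvature, so the slices at $t_j$ converge smoothly to $M_*$. By \eqref{mono} they also converge as varifolds. Thus (C1) holds, and by \eqref{Mstar} Proposition \ref{Pblow} applies. In particular these slices form a collapsing sequence, and Proposition \ref{Pimp} applies on $[0,t_j]$.

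The times $t_j$ were arbitrary. So for large $j$ the following statements hold on the whole of $J_j$, with uniform constants:
\begin{itemize}
\item the conditions (E1)--(E3) hold with constant $K_*$;
\item the conclusions of Lemma \ref{Lcoll}(b) and (c) hold;
\item for some $\bar R>0$, we have $d(R^{-1}(M_t-z(t)))\le d_0$ whenever $C\lambda(t)\le R\le\bar R$.
\end{itemize}
The last statement follows by contradiction from Lemma \ref{Lslice}.

The function $\lambda$ is locally Lipschitz. For almost every $t\in J_j$, Lemma \ref{Lcoll}(c) and (E3) give
\begin{equation}\label{ode}
-\lambda'\approx|F(z)|=\lambda^\alpha u(z),\qquad C^{-1}\lambda^\eps\le u(z)\le C\lambda^{-\eps}\,.
\end{equation}
Integration yields $\tau_j\le C\lambda_j(0)^{1-\alpha-\eps}<\lambda_j(0)$ for large $j$. Suppose that $\tau_j<T_j$. Then (E1)--(E3) hold with $2K_*$ slightly beyond $\tau_j$. So does (E4), because $\partial_t\cA>0$ at all core points at time $\tau_j$. This contradicts the definition of $\tau_j$. Hence $T_j=\tau_j\to0$, and $\lambda(t)\to0$ as $t\nearrow T_j$.

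\emph{Step 2: the singular time.} Fix a large $j$ and drop the index. By (E1), $z(t)$ converges as $t\nearrow T$ to a point $x_T$, and $|x_T-z(0)|\le K(\lambda(0)+T^{1/m})$. By Lemma \ref{Lall} and \eqref{mono}, $M_t$ converges to a limit $M_T$, smoothly away from $x_T$ and as varifolds. The single-sheet property passes to the limit, so $M_T\setminus\{x_T\}$ is embedded with multiplicity one. By (E3), $F\ne0$ on $M_T$ near $x_T$.

The monotonicity \eqref{mono} and the bound on $\int|H|$ also pass to the limit. The tangent cones of $M_T$ at $x_T$ are therefore stationary integral cones. They satisfy $d\le d_0$, so they lie in $\cC$ by Lemma \ref{Lrigid}(b). We may now apply Proposition \ref{Pblow} to this single flow at times $t_k\nearrow T$, for which $R_k^{-m}t_k\to\infty$. It shows that $M_{t_k}$ is collapsing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tstable}]
Let $\cU$ be the set of hypersurfaces whose flow collapses. By Propositions \ref{Pexist} and \ref{Pmain}, it meets every isotopy class.

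Let $M_0\in\cU$ and let $M_0^i\to M_0$ smoothly. Fix $t_k\nearrow T$. By continuous dependence, we can choose $k(i)\to\infty$ so slowly that the flow from $M_0^i$ exists and is embedded on $[0,t_{k(i)}]$, and at time $t_{k(i)}$ lies in the neighbourhood $\mathcal V_{k(i)}$ of Lemma \ref{Lcoll}(d). These slices form a collapsing sequence. By Proposition \ref{Pmain}, $M_0^i\in\cU$ for large $i$, and the singular times and points converge to $T$ and $x_T$. So $\cU$ is open, and $T$ and $x_T$ are continuous on it.

Parts (i) and (ii), and the convergence to a leaf in (iii), follow from the definition and \eqref{Mstar}. The convergence to a leaf also gives $\max|A|\approx\lambda^{-1}$. Now apply Proposition \ref{Pimp}, with $\tau_k=0$ and any $\eps\in(0,\frac14]$, to the slices $M_{t_k}$ for arbitrary $t_k\nearrow T$. For $t$ near $T$ we obtain \eqref{ode}, \eqref{Hb} and $|F|\le C\rho^{\alpha-\eps}$, with constants depending on $\eps$. Thus $-\lambda'=\lambda^{\alpha+o(1)}$, which integrates to the rate in (iii).

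For (iv), suppose first that $n\ge8$, so that $\alpha>-2$. Take $\eps<\alpha+2$. Lemma \ref{Lbar} with $\beta=\eps-\alpha-2<0$ bounds $h_{p-1}$, and then each of $h_{p-2},\dots,h_0$. If $n=7$ and $p\ge2$, then \eqref{Hb} gives $|\Delta H|\le C\rho^{-1}$, and Lemma \ref{Lbar} with $\beta=-1$ bounds $H$.
\end{proof}

\section{Catenoidal necks}

We now prove Theorem \ref{Tneck}, so $n\ge2$. All hypersurfaces and functions in this section are $O(n)\times O(1)$-invariant. From here on $r$ is the distance to the axis, $\lambda$ is the waist radius, and $D$ is defined with $r$ in place of $\rho$.

A \emph{neck} is generated by a curve $(r,\eta)$, parametrised by arclength $\xi\ge0$, together with its reflection. We write
\[
r'=\cos\theta,\qquad\eta'=\sin\theta,\qquad(r,\eta,\theta)(0)=(\lambda,0,\pi/2)\,.
\]
With $\nu=(\sin\theta,-\cos\theta)$ we have $H=\theta'+(n-1)r^{-1}\sin\theta$, and so
\begin{equation}\label{force}
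r^{n-1}\sin\theta=\lambda^{n-1}+\int_0^\xi Hr^{n-1}\cos\theta\,d\xi\,.
\end{equation}

\begin{lemma}\label{Lneck}
Suppose that $\frac12\le H\le2$ and $r\le\frac14$ on a neck.
\begin{enumerate}
\item[(a)] For $\xi>0$ we have $0<\theta<\pi/2$, $\ \xi\le3r$ and $0<\sin\theta-(\lambda/r)^{n-1}\le2(r-\lambda)$. In particular the neck is embedded and $|y|\approx r$.
\item[(b)] If $|\Delta w|\le r^{-\beta}$ with $0\le\beta<2$, then
\[
|w-w|_{\xi=0}|+r|\nabla w|+r^2|\nabla_{(2)}w|\le Cr^{2-\beta}\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\theta'(0)<0$. While $0<\theta<\pi/2$, equation \eqref{force} gives the bounds on $\sin\theta$, and hence
\[
\cos^2\theta\ge1-\sin\theta\ge(r-\lambda)(r^{-1}-2)\ge\frac{r-\lambda}{2r}\,.
\]
So $\theta$ cannot leave this interval, and $\xi=\int dr/\cos\theta\le3r$. Consequently $\int_0^\xi r^\gamma\,d\xi\le Cr^{\gamma+1}$ for $\gamma>-1$. Part (b) follows from the formula $w'=r^{1-n}\int_0^\xi r^{n-1}\Delta w\,d\xi$.
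\end{proof}

\subsection*{The initial data}
Smooth invariant functions on $\Cat$ are smooth functions of $r\in[1,\infty)$, because $r$ is even in $\xi$ and $r''(0)>0$. The Jacobi field $\Phi$ decreases from $\Phi(1)=1$. It tends to a negative constant if $n\ge3$, and it equals $-\log r+O(1)$ if $n=2$. Also $|\nabla_{(k)}\Phi|\le C_kr^{-k}$ for $k\ge1$.

Fix a smooth compactly supported $\chi:[1,\infty)\to[0,1]$ that equals $1$ near $\{\Phi\ge0\}$. On a neck we now define
\[
u=2\chi(r/\lambda)\,F|_{\xi=0}-F\,.
\]
If $F$ is replaced by $\Phi$ on $\Cat$, this function is comparable to $\log(er)$ for $n=2$ and to $1$ for $n\ge3$. Let $\varphi$ and $\omega$ be as in Theorem \ref{TLiou}(b). Fix $\kappa_0>0$ so small that the same comparison holds, uniformly, for $\Phi+\kappa\varphi$ with $|\kappa|\le\kappa_0$.

Let $\sigma>0$ be small and $|\kappa|\le\kappa_0$. Put $\ell_\sigma=|\log\sigma|$ if $n=2$, and $\ell_\sigma=1$ otherwise. We construct a neck of waist radius $\sigma$ with
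\begin{equation}\label{Fneck}
F=\ell_\sigma^{-1}(\Phi+\kappa\varphi)(r/\sigma)\,.
\end{equation}
To do so we solve the ordinary differential equations for $r$, $\eta$ and $\theta$, together with
\[
-(r^{n-1}h_k')'=r^{n-1}h_{k+1}\qquad(0\le k<p),
\]
where $h_0=H$ and $h_p$ is given by \eqref{Fneck}. We take $h_0(0)=1$ and all other initial values of $h_k$ and $h_k'$ equal to zero. The function \eqref{Fneck} is uniformly bounded for $r\le1$. By Lemma \ref{Lneck}, if $r_0>0$ is small, the solution reaches $r=2r_0$ and satisfies $|H-1|\le Cr_0^2\le\frac14$.

On $\frac32r_0\le r\le2r_0$, use a cutoff function to join the positive graph $\eta(r)$ to the graph $1-\sqrt{1-r^2}$. Continue along the corresponding unit sphere, and reflect. This gives an embedded sphere $M^{\sigma,\kappa}$, which depends continuously on $\kappa$. Let $\Omega\subset\Sigma$ be the part of the initial neck on which $r\le r_0$; this set is kept fixed in time. Differentiating the equations gives, uniformly in $\sigma$ and $\kappa$,
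\begin{equation}\label{nbounds}
|\nabla_{(k)}A|\le C_k|y|^{-k-1}\ \text{ on }\Sigma,\qquad|\nabla_{(k)}F|\le C_kr^{-k}u\ \text{ on }\Omega\,.
\end{equation}

For small $\sigma$, the mean curvature in the joining region is bounded independently of $r_0$. If $n=2$, it follows that $\int H^2\,d\mu\le32\pi+Cr_0^2$. By the Gauss--Bonnet theorem,
\begin{equation}\label{8pi}
\int_\Sigma|A^o|^2\,d\mu=\frac12\int_\Sigma H^2\,d\mu-8\pi\le8\pi+Cr_0^2\,.
\end{equation}

\subsection*{Preserved estimates}
Assume that $\varphi\ne0$. (If $\varphi=0$, omit condition (N4) below and every reference to $\kappa$, $c_0(t)$ and $c_1(t)$.) Since $\Phi$ and $\varphi$ are linearly independent, there are radii $\bar r_1,\bar r_2>1$ for which the equations
\[
F|_{r=\bar r_i\lambda(t)}=c_0(t)\Phi(\bar r_i)+c_1(t)\varphi(\bar r_i),\qquad i=1,2,
\]
determine $c_0(t)$ and $c_1(t)$. Put $\kappa(t)=c_1(t)/c_0(t)$, so that $\kappa(0)=\kappa$. We consider the following conditions on the flow from $M^{\sigma,\kappa}$.
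\begin{enumerate}
\item[(N1)] $|y|\,\cA\le K$ on $\Sigma$.
\item[(N2)] $\frac12\le H\le2$ and $r\le2r_0$ on $\Omega$.
\item[(N3)] $0<u(P)\le KD(P,P')^\eps u(P')$ for all points $P,P'$ of $\Omega$, at any two times.
\item[(N4)] $|c_1|\le\kappa_0c_0$.
\end{enumerate}
They hold at $t=0$ with a uniform constant.

\begin{proposition}\label{Pneck}
There is a constant $K_*$ with the following property. Let $\sigma_j\to0$, $|\kappa_j|\le\kappa_0$ and $\tau_j\le\sigma_j^{1/2}$. Suppose that the flows from $M^{\sigma_j,\kappa_j}$ satisfy \textup{(N1)--(N4)} on $[0,\tau_j]$ with some fixed $K$. Then for large $j$, on $[0,\tau_j]$, the flows are embedded, \textup{(N1)} and \textup{(N3)} hold with $K_*$, the inequalities in \textup{(N2)} are strict, and $c_0>0$. Moreover
\begin{equation}\label{nconc}
-\lambda'\ge C^{-1}\lambda^\eps,\qquad\lambda^m\kappa'-\omega\kappa\to0\ \text{ uniformly as }j\to\infty\,.
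\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the outer region and the mean curvature.} By (N1) and Lemma \ref{Lint}, the first estimate in \eqref{nbounds} holds at all times. Since $\tau_j\to0$, on each set $\{|y|\ge c\}$ the flows differ from their initial data by $o(1)$ in every $C^k$ norm. With Lemma \ref{Lneck}(a), this gives embeddedness and $r<2r_0$ on $\Omega$. It also shows that only points of $\Omega$ come near the origin.

By \eqref{Fneck}, $u$ converges on each $\Omega\cap\{r\ge c\}$ to a positive constant that is independent of $c$. So (N3) gives
\[
C^{-1}r^\eps\le u\le Cr^{-\eps}\,.
\]
On the waist $u=F=-\lambda'$, which proves the first part of \eqref{nconc}. On the support of $\chi(r/\lambda)$, condition (N3) compares $u$ with its value on the waist, and so $|F|\le Cu$ on $\Omega$. By Lemma \ref{Lint}, the second estimate in \eqref{nbounds} holds at all times where $r\le r_0/2$.

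The functions $h_k$ are bounded on $\partial\Omega$. Using Lemma \ref{Lneck}(b) $p$ times gives $|\nabla H|\le Cr^{1-\eps}$. Away from the origin $H$ differs from its initial values by $o(1)$. Hence $|H-1|\le\frac14+o(1)$ on all of $\Omega$, and (N2) is strict.

\emph{Step 2: the blowup.} Let $t_j\in[0,\tau_j]$ and $\lambda(t_j)\le R_j\to0$. Rescale parabolically by $R_j$ about the origin and the time $t_j$. Before rescaling, $\lambda^{1+\eps}$ is uniformly Lipschitz in time, and $R_j^m=o(R_j^{1+\eps})$. So along a subsequence the rescaled waist radius converges, locally uniformly in $s$, to a constant $\bar\lambda\in[0,1]$. By Lemma \ref{Lneck}(a) and \eqref{nbounds}, the rescaled flows converge smoothly to the static catenoid $\bar\lambda\,\Cat$ if $\bar\lambda>0$. If $\bar\lambda=0$, each half converges to $\R^n\setminus\{0\}$.

Let $\delta_j$ be the rescaled value of $u$ at $r=1$, $s=0$. As in Proposition \ref{Pblow}, $F/\delta_j$ subconverges smoothly to a function $v\not\equiv0$ satisfying \eqref{anc} with $\alpha=0$. Suppose that the limiting time interval is bounded. By \eqref{Fneck}, at its left endpoint $v$ is a multiple of some $\Phi+\kappa\varphi$ on the catenoid, and a negative constant on the plane. We then extend $v$ backwards in time by the corresponding explicit solution.

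If $\bar\lambda>0$, we may take $R_j=\lambda(t_j)$. Theorem \ref{TLiou}(b) and (N4) give
\begin{equation}\label{catlim}
v=c\,(\Phi+\bar\kappa e^{\omega s}\varphi),\qquad c>0,\quad|\bar\kappa|\le\kappa_0\,.
\end{equation}
Since the times $t_j$ are arbitrary and the convergence is smooth, this proves $c_0>0$ and the second part of \eqref{nconc}.

\emph{Step 3: if $\bar\lambda=0$, then $v$ is constant.} We work in the rescaled variables, on a bounded time interval. Let $\Omega'$ be the part of $\Omega$ on which $r\le1$ at $s=0$. On $\Omega'$ write $h_k=a_k+b_k$, as in Step 3 of Proposition \ref{Pblow}. We have $|\nabla_{(i)}F|\le C\delta_jr^{-\eps-i}$. Lemma \ref{Lneck}(b), which is invariant under scaling, gives for $k<p$
\[
|a_k|\le C\delta_j,\qquad r^{-1}|\nabla b_k|+|\nabla_{(2)}b_k|=o(1)\,.
\]
Hence $|E_Fb_k|\le o(\delta_j)r^{-1-\eps}$, and the same lemma gives $|\partial_sb_k|\le C\delta_j$. Thus
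\begin{equation}\label{dh}
|h_k(\cdot,s_2)-h_k(\cdot,s_1)|\le C\delta_j\quad\text{on }\Omega'\qquad(k<p)\,.
\end{equation}
Put $w=\int_{s_1}^{s_2}v\,ds$, where $s_1<s_2$. By \eqref{hklim} and \eqref{dh}, the functions $\Delta w,\dots,\Delta^pw$ are bounded near the origin. So the radial function $w$ is the sum of a bounded function and a multiple of the fundamental solution of $\Delta$. If $n\ge3$ this multiple is zero, because $w=O(r^{-\eps})$.

If $n=2$, write $w=B\log r+O(1)$, with $B=\lim_{r\to0}r\,\partial_rw$. Off the support of $\chi(r/\lambda)$ we have $F=-u<0$. So $w\le0$, and therefore $B\ge0$. For the opposite inequality we compare \eqref{force} at the times $s_1$ and $s_2$, at a fixed point of $\Omega'$. Along the flow,
\[
\partial_sr=-F\sin\theta,\qquad\partial_s\theta=\partial_\xi F,\qquad\partial_s(r\,d\xi)=-HFr\,d\xi\,.
\]
The change of the left-hand side of \eqref{force}, divided by $\delta_j$, therefore converges to $r\,\partial_rw$. On the right-hand side, $\lambda$ decreases. By \eqref{dh}, the change of $H$ contributes at most $C\delta_jr^2$. The measure $r\cos\theta\,d\xi$ changes by $O(\delta_j)$ in total variation, and $|H|\le2R_j$, so this contributes $o(\delta_j)$. Hence $r\,\partial_rw\le Cr^2$, and $B=0$.

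In all dimensions, then, $w,\Delta w,\dots,\Delta^pw$ are bounded near the origin. Isolated singularities of bounded harmonic functions are removable. So the identity $(-\Delta)^{p+1}w=v(\cdot,s_1)-v(\cdot,s_2)$ holds across the origin in the sense of distributions. It follows that $v$ solves $\partial_sv+(-\Delta)^{p+1}v=0$ on $\R^n\times(-\infty,0)$. By (N3), the mean of $|v|$ over $B_R\times(-R^m,0)$ is $O(R^\eps)$. Interior estimates show that $v$ is constant.

\emph{Step 4: improvement of the constants.} The quantity $|y|\,\cA$ is bounded on the catenoid and on the plane, and it is uniformly bounded on the initial data. By Steps 1 and 2, (N1) therefore holds for large $j$ with a constant independent of $K$.

Fix $\Lambda>1$ and consider pairs in $\Omega$ with $D(P_j,P_j')\le\Lambda$. If they stay away from the origin, or if their blowup is planar, then $u(P_j)/u(P_j')\to1$. Otherwise \eqref{catlim} and the choice of $\kappa_0$ apply. So for large $j$
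\begin{equation}\label{nharn}
u(P)\le C_0(1+\log\Lambda)\,u(P')\quad\text{whenever }D(P,P')\le\Lambda,
\end{equation}
where $C_0$ is independent of $K$ and $\Lambda$. Choose $\Lambda$ with $C_0(1+\log\Lambda)\le\Lambda^\eps$. Lemma \ref{Lchain}, with $r_1=r_0/2$, gives (N3) with a constant independent of $K$.
\end{proof}

The remaining parameter is selected by Wa\.zewski's topological argument \cite{Wa}.

\begin{proof}[Proof of Theorem \ref{Tneck}]
Take $K=2K_*$, with $K_*$ at least as large as the constant valid at $t=0$. Fix $\sigma$ so small that the conclusions of Proposition \ref{Pneck} hold for all $|\kappa|\le\kappa_0$, with $|\lambda^m\kappa'-\omega\kappa|<\omega\kappa_0/2$. By continuity, (N1)--(N3) persist as long as the flow exists, (N4) holds and $t\le\sigma^{1/2}$. By \eqref{nconc}, this period has length at most $C\sigma^{1-\eps}$, which we may assume is less than $\sigma^{1/2}$.

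There are thus two possibilities for each parameter. Either $\kappa(t)$ reaches $\pm\kappa_0$ at a first time before $T$, or $T\le C\sigma^{1-\eps}$ and (N1)--(N4) hold on $[0,T)$. In the first case $\pm\kappa'>0$ at that time. By continuous dependence, the set of parameters that exit through $\kappa_0$ and the set that exit through $-\kappa_0$ are relatively open in $[-\kappa_0,\kappa_0]$. They are disjoint, and they contain $\kappa_0$ and $-\kappa_0$ respectively. So the second case occurs for some parameter.

The corresponding flow is embedded on $[0,T)$. By (N1) and Lemma \ref{Lint}, it converges smoothly away from the origin, and $\lambda(t)\to0$ as $t\nearrow T$. Its mean curvature is bounded by (N2). Lemma \ref{Lneck}(a) and \eqref{nbounds} show that $\lambda(t)^{-1}M_t$ converges to $\Cat$.

Steps 2 and 3 above apply also to this single flow at times $t_k\nearrow T$. So for every $\Lambda$, inequality \eqref{nharn} holds at all sufficiently small scales. Applying Lemma \ref{Lchain} on each time slice, with an arbitrarily small exponent, gives $-\lambda'=u|_{\xi=0}=\lambda^{o(1)}$. Hence $\lambda=(T-t)^{1+o(1)}$. The final assertion of the theorem follows from \eqref{8pi} by taking $r_0$ small.
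\end{proof}

\end{document}
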